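\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\scC}{\mathscr C}
\newcommand{\sd}{\mathsf d}
\newcommand{\sR}{\mathsf R}
\newcommand{\w}{\mathrm w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ball}{Ball}
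\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Scaling limit of critical level-set percolation]{The metric scaling limit of critical level-set percolation on expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The level-sets of the zero-average Gaussian free field on a finite metric graph define a bond percolation model. Goswami and Pal located its critical window on bounded-degree expanders, found the order of the largest cluster there, and placed the model conjecturally in the Erd\H{o}s--R\'enyi universality class. We prove this conjecture at the level of metric measure spaces. Along every sequence of bounded-degree expanders, and throughout the window, the rescaled clusters converge in the Gromov--Hausdorff--Prokhorov sense to the continuum random graph of Addario-Berry, Broutin and Goldschmidt. This holds jointly for the graph distance and the effective resistance, with deterministic normalizations of order $|V|^{1/3}$. Limit laws for the diameters and for the random walk on the clusters follow. We assume nothing about regularity, symmetry, girth or local convergence of the graphs.
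\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
The critical Erd\H{o}s--R\'enyi graph on $n$ vertices is understood at three levels of precision. Its largest components have volume of order $n^{2/3}$ in a window of relative width $n^{-1/3}$. The rescaled volumes have a limit law, found by Aldous \cite{Ald}. Finally, the components themselves, with distances divided by $n^{1/3}$, converge to the \emph{continuum random graph} \cite{ABG,ABGM}. Convergence to this object is the strongest of the usual meanings of membership in the Erd\H{o}s--R\'enyi universality class.

Such convergence is known for many random graph models \cite{BBSW}, including the vacant set of random walk on a random regular graph \cite{BS}. Deterministic graphs are harder, since one cannot average over the graph. For Bernoulli percolation, the Erd\H{o}s--R\'enyi scaling limit was obtained on the hypercube in \cite{BBN} and on high-dimensional tori in \cite{BN}; see \cite{BH} for the corresponding result on $\mathbb Z^d$. Those works concern specific transitive graphs and rest on detailed prior information about percolation on them.

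Level-sets of the zero-average Gaussian free field (GFF) were studied off criticality on locally tree-like expanders in \cite{AC,Cer,CK}. Goswami and Pal \cite{GP1} considered the metric graph version of the model, which goes back to Lupu \cite{Lup} in the transient setting. Using only a degree bound and a spectral gap, they showed that the critical window is $|h|=O(n^{-1/3})$ and that the largest cluster has volume of order $n^{2/3}$ inside it. They describe the model as conjecturally in the Erd\H{o}s--R\'enyi class. Their sequel \cite{GP2} treats the supercritical phase. Neither paper gives a limit law or information on distances within critical clusters. On $\mathbb Z^d$, intrinsic exponents of the metric graph clusters were obtained for large $d$ in \cite{GN}, and scaling limits for $d=3,4,5$ are the subject of \cite{CD}.

We prove convergence to the continuum random graph under exactly the hypotheses of \cite{GP1}.

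\subsection{Main results}
Let $\cG=(V,E)$ be a finite simple connected graph with $n$ vertices and degrees $d_x$. Put $m=\sum_xd_x$ and, for $f\in\mathbb R^V$,
\[
\bar f=\frac1m\sum_xd_xf(x),\qquad \|f\|^2=\sum_xd_xf(x)^2,\qquad \cE(f)=\sum_{xy\in E}(f(x)-f(y))^2 .
\]
We call $\cG$ a \emph{$(D,\gamma)$-expander} if all degrees are at most $D$ and $\cE(f)\ge\gamma\|f-\bar f\|^2$ for all $f$. The zero-average GFF $\varphi$ has density proportional to $e^{-\cE(f)/2}$ on $\{\bar f=0\}$. Replace each edge by a unit interval and extend $\varphi$ by independent standard Brownian bridges. An edge $xy$ is \emph{open at level $h$} if $\varphi\ge h$ along it. Given the vertex values, these events are independent and have probabilities
\begin{equation}\label{eq:open}
1-\exp\big(-2(\varphi_x-h)_+(\varphi_y-h)_+\big).
\end{equation}
Let $\scC^h_i$ be the $i$-th largest cluster of open edges. It carries its graph distance $\sd$, its effective resistance $\sR$ (with unit conductances), and the counting measure $|\cdot|$.

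For $\lambda\in\mathbb R$, let $(\cM^\lambda_i,\sd,\mu)_{i\ge1}$ be the continuum random graph. It is the limit of the ranked components of $G(n,n^{-1}+\lambda n^{-4/3})$, with distances divided by $n^{1/3}$ and volumes by $n^{2/3}$. Each $\cM_i^\lambda$ is a real tree with finitely many pairs of points identified, so it also has a resistance metric $\sR$.

\begin{theorem}[Erd\H{o}s--R\'enyi scaling limit]\label{thm:main}
Let $D<\infty$ and $\gamma>0$. There are $c,C\in(0,\infty)$ depending only on $D$ and $\gamma$, and for each $(D,\gamma)$-expander $\cG$ with $n\ge C$ vertices there are numbers
\[
\tau,b\in[cn^{2/3},Cn^{2/3}],\qquad a,a'\in[cn^{1/3},Cn^{1/3}]
\]
depending only on $\cG$, with the following property. Let $\lambda\in\mathbb R$ and $h=-\lambda\tau^{-1/2}$. Along every sequence of $(D,\gamma)$-expanders with $n\to\infty$,
\[
\Big(\scC^h_i,\frac{\sd}{a},\frac{|\cdot|}{b}\Big)_{i\ge1}\longrightarrow(\cM^\lambda_i,\sd,\mu)_{i\ge1}
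\quad\text{and}\quad
\Big(\scC^h_i,\frac{\sR}{a'},\frac{|\cdot|}{b}\Big)_{i\ge1}\longrightarrow(\cM^\lambda_i,\sR,\mu)_{i\ge1}
\]
jointly in law, in the product Gromov--Hausdorff--Prokhorov (GHP) topology.
\end{theorem}

The local geometry of $\cG$ thus affects the limit only through four scale factors. The proof defines them, but gives no closed formula.

\begin{corollary}[Diameter and random walk]\label{cor:main}
In the setting of Theorem~\ref{thm:main}, fix $i\ge1$.
\begin{enumerate}
\item[(a)] $\diam(\scC_i^h)/a$ converges in law to $\diam(\cM_i^\lambda)$.
\item[(b)] Let $X$ be the walk on $\scC_i^h$ that starts at a uniform vertex and crosses each edge at rate one. Then $(X_{a'bt})_{t\ge0}$ converges to the Brownian motion on $\cM_i^\lambda$ of \cite{Cr1}. More precisely, the rescaled resistance spaces can be coupled and isometrically embedded in a common space so that the conditional laws of the walks converge weakly, almost surely.
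\end{enumerate}
\end{corollary}

\subsection{Proof outline}
\begin{itemize}
\item \textbf{A massive reference field.} An algorithm that inspects $O(n^{2/3})$ vertices cannot reliably tell the zero-average field from the GFF with killing rate $n^{-1/3}$. All large clusters can be found within this budget. Statements about them that hold with high probability may therefore be proved for the massive field, which has independent cluster signs and is monotone in the domain.

\item \textbf{Contacts and capacity.} The number of edges between two large clusters $A$ and $B$, weighted by the field, is close to $m^{-1}$ times the capacity of $A$ times the field mass of $B$. This count is symmetric in $A$ and $B$, so capacity must be proportional to mass. The exploration martingale of \cite{GP1} then yields Aldous' Brownian motion with parabolic drift.

\item \textbf{Exchangeability along paths.} Raising the level breaks a cluster into small pieces, called blobs as in \cite{BBSW}. The contact estimate shows that they are glued together at nearly uniform points. The blobs along a long path are therefore exchangeable, and both its length and its resistance are proportional to the number of blobs. Unlike in \cite{BBSW,BBN}, we never need to estimate mean distances inside blobs.

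\item \textbf{Monotonicity and the constants.} These arguments produce constants of proportionality that could be random. Domain monotonicity couples two independent copies of each constant so that they are almost surely ordered. This forces the constant to be deterministic.
\end{itemize}

Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:massive} the comparison with the massive field. We study contacts in Section~\ref{sec:contact}, volumes in Section~\ref{sec:volume} and compactness in Section~\ref{sec:tight}. The main results are proved in Section~\ref{sec:limit}.

\smallskip
\noindent\emph{Notations and conventions.} We fix a sequence of $(D,\gamma)$-expanders, take $n$ large, and write
\[
N=n^{2/3},\qquad \kappa=n^{-1/3}=N^{-1/2}.
\]
Constants $c,C$ may depend on $D$, $\gamma$ and, where a level $h=O(\kappa)$ is involved, on the bound for $|h|/\kappa$. ``With high probability'' (w.h.p.) means with probability tending to one. The symbols $O_P$ and $o_P$ refer to tightness and to convergence to zero in probability.

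\section{Preliminaries}\label{sec:prelim}

\subsection{Two Gaussian fields on the metric graph}
On the metric graph $\widetilde\cG$ we put $\cE(f)=\int|f'|^2$, and we write $|K|$ for the number of vertices in $K\subset\widetilde\cG$. Let $\cE_\kappa(f)=\cE(f)+\kappa\|f\|^2$. We use two laws for a field $\psi$ on $\widetilde\cG$.
\begin{itemize}
\item Under $\P$, $\psi=\varphi-h$ for a given $h=O(\kappa)$.
\item Under $\Q$, the vertex values have density proportional to $e^{-\cE_\kappa(f)/2}$ on $\mathbb R^V$, and are joined by Brownian bridges.
\end{itemize}
An edge is \emph{open} if $\psi$ does not vanish on it, and $\omega$ is the set of open edges. A \emph{cluster} is the closure of a component of $\{\psi\ne0\}$ that contains a vertex. Distances in a cluster always refer to its graph of open edges. Under $\P$ the positive clusters are the $\scC_i^h$, apart from isolated vertices. We set
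\[
S_K=\sum_{x\in K\cap V}d_x|\psi_x|,\qquad T_K=\sum_{x\in K\cap V}d_x\psi_x,\qquad \w(K)=\sum_{x\in K\cap V}(1+|\psi_x|).
\]

An \emph{exploration} reveals $\psi$ either at a new vertex or continuously along an edge, using only the values seen so far and independent randomness. Let $\cF_K$ be the information available when the explored set is $K$. By the strong Markov property, the conditional law given $\cF_K$ is computed as if $K$ were deterministic. During continuous steps, the conditional expectation of a linear functional is a continuous martingale, and its quadratic variation is the decrease of the conditional variance; see \cite{LW,DW,GP1}. If a centered Gaussian field $\zeta$ has energy form $\cL$ and $Y=\cL(g,\zeta)$, then orthogonal projection gives
\begin{equation}\label{eq:proj}
\Var Y-\Var(Y\mid\cF_K)=\min\{\cL(f,f):f=g\text{ on }K\}.
\end{equation}

Since $\bar f^2\le\cE_\kappa(f)/N$, the spectral gap implies
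\begin{equation}\label{eq:poincare}
\sum_{x\in U}f(x)^2\le C(1+|U|/N)\,\cE_\kappa(f),\qquad U\subset V.
\end{equation}
By duality, the $\Q$-covariance matrix of $\psi|_U$ has norm at most $C(1+|U|/N)$. Conditioning only decreases it. Under $\P$ the norm is at most $1/\gamma$.

\begin{lemma}[Lattice animals]\label{lem:animal}
Let $\zeta$ be a centered Gaussian field on $V$ whose covariance matrix on each set of at most $v$ vertices has norm at most $\sigma^2$. Let $|U_0|\le v$. Outside an event of probability $e^{-v}$, we have $\sum_{x\in U}\zeta_x^2\le C\sigma^2v$ for every $U$ with $|U|\le v$ whose components in $\cG$ all meet $U_0$.
\end{lemma}
\begin{proof}
There are at most $2^{(D+1)v}$ such sets, and each satisfies $\E\exp(\sum_U\zeta_x^2/4\sigma^2)\le2^{v/2}$.
\end{proof}

\subsection{Zero-average capacity}
Let $K$ be compact, with finitely many components and with $V_K:=V\setminus K\neq\emptyset$. Its zero-average capacity \cite{GP1} is
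\[
\cp(K)=\min\{\cE(u):u|_K=0,\ \bar u=1\}.
\]
Let $u_K$ be the minimizer, and let $\nu_K=\cp(K)/m$. For $y\in V_K$, let $q_y$ be the sum of $1/\ell$ over the edges at $y$ that meet $K$, where $\ell\le 1$ is the distance from $y$ to $K$ along the edge. Define $L_Kg(y)=q_yg(y)+\sum_z(g(y)-g(z))$, the sum being over edges $yz$ disjoint from $K$. The Euler--Lagrange equation and the definition of $L_K$ give
\begin{equation}\label{eq:EL}
L_Ku_K(y)=\nu_Kd_y,\qquad L_K1(y)=q_y .
\end{equation}
Call $K$ \emph{sparse} if it is covered by the edges incident to at most $n^{3/4}$ vertices.

\begin{lemma}\label{lem:cap}
The capacity is increasing, and $\cp(K)\ge\gamma\|u_K-1\|^2\ge\gamma|K|$. For sparse $K$ and $K'$:
\begin{enumerate}
\item[(a)] $0\le u_K\le2$;
\item[(b)] if $K'\setminus K$ is covered by the edges incident to $U\subset V$, then $\cp(K')\le\cp(K)+C|U|$;
\item[(c)] $\cp(K\cup K')\le(1+o(1))(\cp(K)+\cp(K'))$.
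\end{enumerate}
\end{lemma}
\begin{proof}
The first sentence follows from the definition and the spectral gap. In (b) we may take $|U|\le n^{3/4}$. Let $g$ be $0$ at vertices within distance one of $U$, be $2$ at the other vertices, and be linear on edges. Given (a), the function $u_K\wedge g$ vanishes on $K'$, has energy at most $\cp(K)+C|U|$, and has mean at least $1-C|U|/m$. Applied first with $K=\emptyset$ and $u_K=1$, this shows that sparse sets have capacity $O(n^{3/4})$. It then shows that (a) implies (b).

For (a), the semigroup generated by $-d^{-1}L_K$ is positive and is dominated by that of the continuous-time random walk on $\cG$. Hence \eqref{eq:EL} gives
\[
0\le u_K\le\nu_Kt+1+e^{-\gamma t}\|u_K-1\|\qquad(t>0),
\]
and we take $t=\gamma^{-1}\log n$. For (c), use $u_K\wedge u_{K'}$. Its mean is $1-o(1)$, because the mean of $|u_K-1|$ is at most $(\cp(K)/\gamma m)^{1/2}$.
\end{proof}

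Under $\P$, the \emph{Dirichlet martingale} of \cite{GP1} is $M_K=\cE(\varphi,1-u_K)$. Along an exploration it is a martingale. By \eqref{eq:proj}, its quadratic variation during continuous steps is the increase in capacity, and its jump at a new vertex is conditionally Gaussian with variance equal to the jump in capacity. By \cite[Lemma 4.2]{GP1}, $M_K$ equals $\nu_K\sum_yd_y\mathbf E_y[\varphi(X_{H_K})]$, where $X_{H_K}$ is the point at which Brownian motion on $\widetilde\cG$ started at $y$ first hits $K$. Separating the terms with $y\in K$, we get
\begin{equation}\label{eq:Z}
Z_K:=M_K-h\cp(K)-\nu_KT_K\ \text{ is a combination of the values $\psi|_{\partial K}$ with coefficients $\ge0$.}
\end{equation}

\subsection{The continuum random graph}
The masses $\mu(\cM_i^\lambda)$ are distributed as the ranked lengths of the excursions of $\mathsf B_t+\lambda t-t^2/2$ above its running minimum, where $\mathsf B$ is a standard Brownian motion. They are almost surely positive, distinct and square summable.

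For $\theta>0$, let $(s_i)$ be distributed as the masses of $\cM^{\lambda-\theta}$. Let $\Gamma_\theta$ be the multigraph on $\mathbb N$ with vertex masses $s_i$ and with independent Poisson$(\theta s_is_j)$ numbers of edges between distinct $i$ and $j$. By \cite{Ald},
\begin{equation}\label{eq:MC}
\text{the ranked component masses of $\Gamma_\theta$ are distributed as the masses of $\cM^\lambda$.}
\end{equation}

Fix $k\ge2$. We \emph{mark} a graph by sampling $k$ points from each of its $k$ largest components, independently and according to mass. The \emph{skeleton} consists, in each marked component, of the smallest connected subgraph that contains the marks and all cycles. A skeleton vertex is \emph{ordinary} if it is unmarked and has degree two in the skeleton. The other skeleton vertices divide it into \emph{segments}. The same definitions apply to $\cM^\lambda$, whose skeleton has finitely many segments and has the marks as distinct leaves. The next lemma is a form of the duality between cutting and coalescence studied in \cite{Ros}.

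\begin{lemma}\label{lem:skeleton}
The skeleton of $\Gamma_\theta$ is almost surely finite. Give its edges length $1/\theta$. As $\theta\to\infty$, its shape and segment lengths, jointly with the component masses, converge in law to those of $\cM^\lambda$.
\end{lemma}
\begin{proof}
Take the marked Erd\H{o}s--R\'enyi graph with parameter $\lambda$. The proof in \cite{ABG} gives the joint convergence of spanning trees and of the endpoints of the remaining edges, hence of the skeleton. Obtain the graph with parameter $\lambda-\theta$ by deleting edges independently with probability $(\theta+o(1))n^{-1/3}$. Contract the resulting components and join them by the deleted edges, discarding loops. This multigraph converges to $\Gamma_\theta$, along with its component masses \cite{Ald}.

The deleted edges on the skeleton converge to a Poisson process of rate $\theta$. The skeleton pieces between them have diameter of order $n^{1/3}$, so by \cite{ABG} they lie in components of tight rank. Therefore the skeleton of the contracted graph converges to that of $\Gamma_\theta$, and the latter is finite. When every segment receives at least two Poisson points, the skeleton of $\Gamma_\theta$ is obtained by replacing each segment by a path with one edge per point. The law of large numbers completes the proof.
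\end{proof}

Let $\mathscr H$ be the Hausdorff measure with gauge $r^2\log\log(1/r)$. We say that a metric measure space has \emph{density} $\chi\in(0,\infty)$ if its measure equals $\chi\mathscr H$.

\begin{lemma}\label{lem:density}
There is a universal $\chi_0$ such that, almost surely, for all $i$ and all $\alpha>0$, both $(\cM_i^\lambda,\alpha\sd,\mu)$ and $(\cM_i^\lambda,\alpha\sR,\mu)$ have density $\chi_0\alpha^{-2}$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.1 and Corollary 1.2]{DLG}, the Brownian continuum random tree has a deterministic density, which does not depend on its mass. Given its mass, the tree underlying $\cM_i^\lambda$ has a law absolutely continuous with respect to that of the Brownian tree \cite{ABG}. Away from the identified points, $\sd$ is locally the tree metric. Since the cycle space is finite-dimensional, $\sR=\sd-O(\sd^2)$ at short distances. Finally, multiplying distances by $\alpha$ multiplies $\mathscr H$ by $\alpha^2$.
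\end{proof}

\section{Comparison with the massive field}\label{sec:massive}
In this section we prove three estimates under $\Q$, and then show how to pass from $\Q$ to $\P$. We use two consequences of Lupu's isomorphism \cite{Lup}, which identifies $\psi^2/2$ under $\Q$ with the occupation field of a loop soup.
\begin{itemize}
\item \emph{Sign symmetry.} Given $|\psi|$, the signs of the clusters are independent and uniform. This remains true with zero boundary values on a compact set $K$.
\item \emph{Domain monotonicity.} Keeping only the loops that avoid $K$ couples the field $\psi^K$ with zero boundary values on $K$ to $\psi$ so that $|\psi^K|\le|\psi|$.
\end{itemize}
Let $G$ be the covariance of $\psi$ under $\Q$, and let $r_{xy}\ge0$ be its correlation. Then $c\le G(x,x)\le C$ and $\sum_yd_yG(x,y)=1/\kappa$. By sign symmetry, $x$ and $y$ lie in the same cluster with probability $\frac2\pi\arcsin r_{xy}$. So the cluster $\cC_x$ of $x$ satisfies
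\begin{equation}\label{eq:chi}
\E_\Q|\cC_x|\le C/\kappa .
\end{equation}

\subsection{Estimates for the massive field}
Let $(e_i)$ be an eigenbasis of the normalized Laplacian, orthonormal for $\|\cdot\|$. The eigenvalues are $\gamma_0=0$ and $\gamma_i\in[\gamma,2]$ for $i\ge1$.

\begin{lemma}[Volume and field mass]\label{lem:vol}
Let $\beta_x=(2/\pi G(x,x))^{1/2}$ and $\beta=m^{-1}\sum_x\beta_x\in[c,C]$. Then $\E_\Q\sum_{\cC}(|\cC|-\beta S_\cC)^2\le Cn$, the sum being over all clusters.
\end{lemma}
\begin{proof}
By sign symmetry, the left side is the variance of
\[
\sum_x(\sgn\psi_x-\beta_x\psi_x)+\sum_x(\beta_x-\beta d_x)\psi_x .
\]
The first sum has variance $\frac2\pi\sum_{x,y}(\arcsin r_{xy}-r_{xy})\le C\sum_{x,y}G(x,y)^2\le C\sum_i(\gamma_i+\kappa)^{-2}\le Cn$. The coefficients of the second sum add up to zero, so its variance is at most $Cn$ by the spectral gap.
\end{proof}

\begin{lemma}[Small values]\label{lem:small}
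Let $\Lambda_x=1+\sum_{y\sim x}|\psi_y|$. Under $\Q$, given $\omega$ and $(|\psi_y|)_{y\in V\setminus\{x\}}$, the probability that $|\psi_x|\le t$ is at most $Ct\Lambda_x$. If $x$ has an open edge, it is at most $C(t\Lambda_x)^2$. Moreover, if $F$ is a set of oriented edges determined by $\omega$ and independent randomness, then
\begin{equation}\label{eq:ratio}
\sum_{xy\in F}|\psi_x|/|\psi_y|=O_P(|F|\log^3n).
\end{equation}
\end{lemma}
\begin{proof}
By the bridge formula \eqref{eq:open}, the conditional density of $|\psi_x|$ is proportional to
\[
e^{-(1+\kappa)d_xt^2/2}\prod_{xy\text{ open}}\sinh(t|\psi_y|)\prod_{xy\text{ closed}}e^{-t|\psi_y|}.
\]
On $[0,1/\Lambda_x]$ the exponential factors lie in $[c,1]$, and $\sinh(t)/t$ is increasing. This gives the two bounds. W.h.p.\ $n^{-2}\le|\psi_z|\le\log n$ at all vertices. Restricted to this event, each term in \eqref{eq:ratio} has conditional mean at most $C\log^3n$ given $\omega$.
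\end{proof}

The next estimate must allow the boundary conditions created by a breadth-first search. A \emph{state} consists of a set $K$ made of vertices and finitely many closed intervals, a non-empty set $\cA\subset K\cap V$ of \emph{active} vertices, and boundary values that are positive on $\cA$ and zero on the rest of $\partial K$. Each interval must lie in an edge with an endpoint in $K\setminus\cA$. Let $\cD$ be the set of vertices of $V_K$ joined to $\cA$ by open edges.

\begin{lemma}[Tail bound with boundary values]\label{lem:tail}
Under $\Q$ conditioned on any state, for $0<t\le N$, the probability that $\w(\cD)\ge t$ is at most $C\w(\cA)/\sqrt t$.
\end{lemma}
\begin{proof}
Let $v$ be a small constant times $t$. We may assume that $\w(\cA)^2$ is at most a small constant times $v$. Form a network on $V_K\cup\cA\cup\{\dagger\}$ as follows. Keep the edges inside $V_K$ and those between $V_K$ and $\cA$. Join $y\in V_K$ to $\dagger$ with conductance $\hat q_y$, equal to $\kappa d_y$ plus the terms of $q_y$ that lead to zero boundary values.

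Let $Y=\sum_y\hat q_y\psi_y$, and explore $\cD$ continuously along the kept edges. Then $\E[Y\mid\cF_\cdot]$ is a nonnegative continuous martingale. Its initial value is the current from $\cA$ to $\dagger$, which is at most $D\w(\cA)$. The conditional variance of $Y$ is $\sum_y\hat q_y$ minus the effective conductance between $\dagger$ and the explored set, which includes $\cA$. This conductance is initially at most $D|\cA|$. If $|\cD|\ge v$, it is eventually at least $cv-D|\cA|$: apply \eqref{eq:poincare} to the equilibrium potential multiplied by $1_{V_K}$. In that case the quadratic variation reaches $cv/2$ while the martingale stays nonnegative. Hence $|\cD|\ge v$ has probability at most $C\w(\cA)/\sqrt v$.

Let $g$ be the conditional mean of $\psi$ on $V_K$, extended by zero. It minimizes the network energy given the boundary values. Comparison with the zero function gives $\cE_\kappa(g)\le C\w(\cA)^2\le Cv$. Apply \eqref{eq:poincare} to $g$ and Lemma~\ref{lem:animal} to $\psi-g$. Outside an event of probability $e^{-v}$, the bound $|\cD|<v$ then implies $\w(\cD)\le Cv<t$.
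\end{proof}

\subsection{Contiguity}
Under both laws,
\begin{equation}\label{eq:tail}
\Pr[|\cC_x|\ge v]\le C(v^{-1/2}+\kappa).
\end{equation}
For $\Q$ this follows from Lemma~\ref{lem:tail}. For $\P$ it is \cite[Lemma 7.3]{GP1}, applied to $\varphi$ and $-\varphi$. (By \eqref{eq:Z}, a Brownian motion with drift $-h$ has to stay nonnegative for time $\gamma v-C$.)

Let \emph{seeds} arrive at each vertex at the times of independent Poisson processes of rate $1/N$. Let $K(s)$ be the union of the clusters that have received a seed by time $s$. The following facts hold under both laws, by \eqref{eq:tail} and Lemma~\ref{lem:animal}. Here $s>0$ and $\delta\in(0,1)$ are fixed.
\begin{enumerate}
\item[(K1)] The clusters with at least $\delta N$ vertices have expected total volume at most $CN/\sqrt\delta$. All of them lie in $K(s)$, outside an event of probability $C\delta^{-3/2}e^{-s\delta}$.
\item[(K2)] The clusters in $K(s)$ with fewer than $\delta N$ vertices have expected total volume at most $Cs\sqrt\delta N$.
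\item[(K3)] $|K(s)|$ and $\sum_{x\in K(s)\cap V}\psi_x^2$ are $O_P(N)$. In particular $S_U\le O_P(1)\sqrt{|U|N}$, uniformly over $U\subset K(s)$. Also $|K(s)|/N\to0$ in probability as $s\to0$, uniformly in $n$.
\end{enumerate}

\begin{proposition}\label{prop:contig}
For fixed $s$, the joint laws of the seeds, $K(s)$ and $\psi|_{K(s)}$ under $\P$ and under $\Q$ are mutually contiguous.
\end{proposition}
\begin{proof}
We extract a white noise from both fields, as in \cite{DGRS,Cer,GP2}. With independent standard Gaussians $\xi_i,\xi_i'$, put $\zeta=\frac12\sum_{i\ge1}\xi'_ie_i$ and
\[
Y=-h+\sum_{i\ge1}\Big(\frac1{\gamma_i}-\frac14\Big)^{1/2}\xi_ie_i,\qquad
Y'=\frac{\xi_0}{\sqrt{\kappa m}}+\sum_{i\ge1}\Big(\frac1{\gamma_i+\kappa}-\frac14\Big)^{1/2}\xi_ie_i .
\]
Then $Y+\zeta$ and $Y'+\zeta$ have the vertex laws of $\P$ and $\Q$. The difference $Y-Y'$ is a constant of size $O_P(\kappa)$ plus a centered Gaussian field whose covariance has norm $O(\kappa^2)$. The covariance of $\zeta$ is $\frac14(1_{x=y}/d_x-1/m)$, which is at least $c$ times the identity on any set of $o(n)$ vertices.

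Condition on $Y$, $Y'$, the seeds and the centered bridges. One finds $K(s)$ and $\psi|_{K(s)}$ by querying vertex values one at a time, each vertex being a seed or a neighbor of an earlier one. Stop after $LN$ queries. By (K3), for large $L$ the search finishes with probability close to one under either law.

The likelihood ratio of the answers is an exponential martingale with conditionally Gaussian steps. Its total variance is the squared Cameron--Martin norm of $(Y-Y')|_U$, where $U$ is the queried set. This is at most $C\sum_{x\in U}(Y_x-Y_x')^2$. Let $J$ be the maximum of this bound over all possible $U$. Lemma~\ref{lem:animal} gives $J=O_P(\kappa^2N)=O_P(1)$. In either direction the likelihood ratio has conditional second moment at most $e^J$, and the Cauchy--Schwarz inequality gives contiguity.
\end{proof}

We say that a statement holds \emph{for large clusters} if, for every $\delta>0$, it holds w.h.p.\ for all clusters (or pairs of distinct clusters) with at least $\delta N$ vertices. By (K1) we obtain the following.

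\begin{corollary}[Transfer]\label{cor:transfer}
A statement about clusters and the field on them holds for large clusters under $\P$ if and only if it does under $\Q$.
\end{corollary}

Tightness and iterated limits transfer as well: let the extra parameter vary arbitrarily slowly with $n$.

\section{Contacts between large clusters}\label{sec:contact}
When the level is lowered slightly, an edge between two clusters opens with probability proportional to the sum of the heights at its ends. This leads us to study, for disjoint sets $A$ and $B$,
\[
\Delta(A,B)=\sum_{xy\in E:\ x\in A,\ y\in B}(|\psi_x|+|\psi_y|).
\]

\begin{proposition}[Contact formula]\label{prop:contact}
Under either law, large clusters $A\ne B$ are joined by $O_P(\sqrt N)$ edges of $\cG$, and
\begin{equation}\label{eq:contact}
\Delta(A,B)=\nu_AS_B+o_P(\sqrt N).
\end{equation}
For fixed $s$, the same holds with $A=K(s)$ and $B$ any large cluster outside $K(s)$.
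\end{proposition}

The proof uses that large clusters can be found by a search which sees each given vertex with small probability. This idea is borrowed from \cite{SS}.

\begin{proof}
It suffices to work under $\Q$.

\emph{Step 1: first zeros.} For a closed oriented edge $xy$, let $\ell_{xy}$ be the distance to $y$ from the first zero of $\psi$ met when starting from $x$. Condition on $\omega$ and the vertex values. By reflection, this zero has the law of the first zero of a bridge from $|\psi_x|$ to $-|\psi_y|$. After the time change $t\mapsto t/(1-t)$, the variable $1/\ell_{xy}-1$ is the hitting time of $0$ by a Brownian motion started at $|\psi_x|$ with drift $-|\psi_y|$. Consequently
\begin{equation}\label{eq:IG}
|\psi_y|/\ell_{xy}\ \text{ has conditional mean }|\psi_x|+|\psi_y|\text{ and variance }|\psi_x|/|\psi_y|,
\end{equation}
independently for different edges. If $K$ is a union of clusters, then $q_y=\sum_{x\in K,\,x\sim y}1/\ell_{xy}$. By \eqref{eq:IG} and \eqref{eq:ratio}, we have $\sum_yq_y=O_P(N\log^3n)$ when $K$ is $K(s)$ or a large cluster.

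\emph{Step 2: a second moment.} Let $K$ be $K(s)$ or the cluster of a given vertex. Condition on $\cF_K$, and suppose that $|K|\le LN$ and $\sum_yq_y\le n^{3/4}$. The estimates below are uniform over such $K$. On $V_K$ the field is centered, with precision matrix $\cL=L_K+\kappa d$.

Place fresh seeds on $V_K$ with intensity $s'/N$ per vertex. Let $K'$ be the vertex set of their clusters, and let $U$ consist of $K'$ and its neighbors in $V_K$. By domain monotonicity and \eqref{eq:chi},
\begin{equation}\label{eq:reveal}
\Pr[y\in U]\le Cs'\kappa\qquad(y\in V_K).
\end{equation}
In particular $|K'|=O_P(N)$, and there are $O_P(\sqrt N)$ edges between $K$ and $K'$.

Let $f=1-u_K\in[-1,1]$. Put $Y=\sum_y\cL f(y)\psi_y$, and $Y_B=\sum_{y\in B}\cL f(y)|\psi_y|$ for a cluster $B$. By sign symmetry, $\sum_{B\subset K'}\sgn(B)Y_B$ is the conditional expectation of $Y$ given the seeds, $K'$ and $\psi|_{K'}$, and its second moment is $\E\sum_{B\subset K'}Y_B^2$. Given the seeds and the centered bridges inside $V_K$, this information is found by successively querying the vertices of $U$. Jensen's inequality and \eqref{eq:proj}, with test function $f1_U$, therefore give
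\[
\E\sum_{B\subset K'}Y_B^2\le\E\sum_{y\in U}(q_y+3d_y)f(y)^2\le Cs'\kappa\Big(\sum_yq_y+\|f\|^2\Big)=o(N).
\]
Here we used \eqref{eq:reveal} and $\|f\|^2\le\cp(K)/\gamma=O(N)$.

By \eqref{eq:EL}, $\cL f(y)=q_y-\nu_Kd_y+\kappa d_yf(y)$. The last term contributes to $Y_B$ at most
\[
C\kappa\,|K'|^{1/2}\,\|f1_U\|\max_{V_K}|\psi|=O_P(N^{1/4}\log n),
\]
again by \eqref{eq:reveal}. Thus, for all clusters $B$ in $K'$,
\begin{equation}\label{eq:onesided}
\sum_{y\in B}q_y|\psi_y|=\nu_KS_B+o_P(\sqrt N).
\end{equation}
Letting $s'\to\infty$ extends \eqref{eq:onesided} and the edge count to all large clusters outside $K$.

\emph{Step 3: conclusion.} The conditional failure probability in Step 2 is uniformly small, and the expected number of clusters with at least $\delta N$ vertices is bounded. With Step 1, it follows that \eqref{eq:onesided} and the edge count hold for $K=K(s)$, and simultaneously for all large clusters $K=A$. By \eqref{eq:IG} and \eqref{eq:ratio}, the left side of \eqref{eq:onesided} has conditional mean $\Delta(K,B)$ and conditional variance $O_P(\sqrt N\log^3n)$, given $\omega$ and the vertex values. This proves \eqref{eq:contact}.
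\end{proof}

\section{Exploration and cluster volumes}\label{sec:volume}
We now combine the contact formula with the Dirichlet martingale. We explore clusters of both signs, so that all boundary values vanish whenever a cluster has been completed.

\subsection{Exploration process}
Work under $\P$, and process the seeds in order up to a fixed time $s$. At a seed that is not yet explored, reveal the value of $\psi$; we call this a \emph{jump}. Then grow its cluster continuously, one edge at a time. Stop if the explored set is about to cease being sparse, which w.h.p.\ does not happen.

At a jump from $K$ to $K\cup\{x\}$, the increment of $M$ is a centered Gaussian with variance
\[
\cp(K\cup\{x\})-\cp(K)=\cE(u_K-u_{K\cup\{x\}})\in[\gamma u_K(x)^2,C].
\]
The other terms in \eqref{eq:Z} change by $O_P(\kappa\log n)$, uniformly over the jumps. By Lemma~\ref{lem:cap}, $u_K\ge1/2$ at all but $o(n)$ vertices. So each seed produces a jump with $Z\ge1/2$, and hence a positive cluster, with conditional probability at least $c$.

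Let $\cC^1,\cC^2,\dots$ be the positive clusters in order of discovery, and let $z_j\ge0$ be the value of $Z$ just after the jump that starts $\cC^j$. We have shown that $\max_jz_j=O_P(\log n)$, and that for fixed $s_1<s_2\le s$, w.h.p.
\begin{equation}\label{eq:zsum}
\text{the $z_j$ that come from seeds in $(s_1,s_2]$ add up to at least $c(s_2-s_1)\sqrt N$.}
\end{equation}

Let $M^+$ be the continuous martingale formed by the increments of $M$ during the continuous growth of positive clusters. While $\cC^j$ grows, $Z$ is nonnegative and goes from $z_j$ to $0$. Let $I_j$ be the increment of $\nu_KT_K$ during this growth. At the completion of $\cC^j$, \eqref{eq:Z} gives
\begin{equation}\label{eq:balance}
M^+-h\langle M^+\rangle-\sum_{i\le j}I_i=-\sum_{i\le j}z_i .
\end{equation}
By Lemma~\ref{lem:cap}(b) and (K3), $|I_j|\le O_P(\kappa)(|\cC^j|+S_{\cC^j})$ uniformly in $j$.

\begin{lemma}\label{lem:abundant}
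Let $0\le s_1<s_2$. Under either law, the volume of the largest cluster in $K(s_2)\setminus K(s_1)$, divided by $N$, is bounded away from zero in probability.
\end{lemma}
\begin{proof}
On the event $|K(s_2)\setminus K(s_1)|\le\eps N$, the bracket $\langle M^+\rangle$ increases by at most $C\eps N$ between the seed times $s_1$ and $s_2$. The left side of \eqref{eq:balance} then changes by $O_P(1)\sqrt{\eps N}$, uniformly in $\eps\le1$. By \eqref{eq:zsum}, this event is unlikely when $\eps$ is small. Now use (K2) and Proposition~\ref{prop:contig}.
\end{proof}

\subsection{Capacity is proportional to mass}
We will twice use the following \emph{monotone coupling} of two samples $\psi,\psi'$ of $\Q$. Sample $K(s)$ and $\psi|_{K(s)}$. Take an independent loop soup, define $|\psi'|$ from all its loops, and define $|\psi|$ outside $K(s)$ from the loops that avoid $K(s)$. Then $\psi'$ is independent of $(K(s),\psi|_{K(s)})$, and $|\psi|\le|\psi'|$ outside $K(s)$. Each cluster of $\psi$ outside $K(s)$ lies in a cluster of $\psi'$.

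\begin{proposition}\label{prop:rho}
There is a deterministic $\rho=\rho(\cG)\in[c,C]$ such that, under either law, $\cp(K)=\rho S_K+o_P(N)$ for large clusters $K$, and also uniformly over $K=K(s')$ with $s'\le s$.
\end{proposition}
\begin{proof}
Work under $\Q$, and put $\varrho(A)=\cp(A)/S_A$. For large clusters, $\varrho\in[c,C]$ by Lemmas~\ref{lem:cap} and~\ref{lem:vol}. Since $\Delta$ is symmetric, \eqref{eq:contact} gives $\varrho(A)=\varrho(B)+o_P(1)$ for large clusters $A,B$. Let $\varrho^*$ be the value of $\varrho$ on the cluster with the largest $S$. We show that $\varrho^*$ concentrates.

In the monotone coupling, let $X=N^{-2}\sum_\cC S_\cC^2$, let $X_s$ be the part of this sum coming from $K(s)$, and let $X'$ be the sum for $\psi'$. Then $X'\ge X-X_s$. The variables $X$ and $X'$ have the same law, with mean $m/(\kappa N^2)\le D$. By (K3), $X_s\to0$ in probability as $s\to0$. Hence $X'-X+X_s\to0$ in probability as $s\to0$, uniformly in $n$.

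Let $B'$ be the cluster of $\psi'$ with the largest $S$. Among the clusters of $\psi$ outside $K(s)$ that lie in $B'$, let $B$ have the largest $S$ (with $S_B=0$ if there is none). Then
\[
S_{B'}(S_{B'}-S_B)\le N^2(X'-X+X_s).
\]
By Lemma~\ref{lem:abundant}, $B'$ is large, so $S_B/S_{B'}$ is close to one when $s$ is small. Also $\cp(B')\ge\cp(B)$. Let $A$ be the largest cluster of $K(s)$, which is large by the same lemma. Given $\eps>0$, we conclude that for small $s$ and large $n$,
\[
\varrho^*(\psi')\ge\varrho(B)-\eps\ge\varrho(A)-2\eps
\]
with probability at least $1-\eps$. But $\varrho(A)=\varrho^*(\psi)+o_P(1)$ is independent of $\psi'$. Thus two independent copies of any subsequential limit of $\varrho^*$ are almost surely ordered, and this limit is constant. We take $\rho$ to be a median of $\varrho^*$.

Now consider $K(s)$. By (K2), (K3) and Lemma~\ref{lem:cap}(b), its small clusters contribute little to either $S$ or $\cp$. So Lemma~\ref{lem:cap}(c) gives $\cp(K(s))\le\rho S_{K(s)}+o_P(N)$. For the converse, take a large cluster $B$ outside $K(s)$, using Lemma~\ref{lem:abundant}. Apply \eqref{eq:contact} to both sides of
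\[
\Delta(K(s),B)\ge\sum_{A\subset K(s):\,|A|\ge\delta N}\Delta(A,B),
\]
and let $\delta\to0$.

For uniformity, take a fine grid in $[0,s]$. With probability close to one, at most one cluster with $\delta N$ or more vertices is discovered in each cell. Every $K(s')$ then differs only by small clusters from its value at an adjacent grid point. Proposition~\ref{prop:contig} transfers the conclusions to $\P$.
\end{proof}

\subsection{The limit of the volumes}
From now on,
\begin{equation}\label{eq:constants}
\tau=(\rho m/2)^{2/3},\qquad b=\beta\tau/\rho,\qquad h(\lambda)=-\lambda\tau^{-1/2},\qquad \mu=|\cdot|/b .
\end{equation}

\begin{theorem}\label{thm:vol}
For $h=h(\lambda)$, the sequence $(\mu(\scC_i^h))_i$ converges in law in $\ell^2$ to the masses of $\cM^\lambda$.
\end{theorem}
\begin{proof}
Fix $s$. Write $M^+=\sqrt\tau\,\mathsf B(\langle M^+\rangle/\tau)$ with $\mathsf B$ a Brownian motion, and put $W(t)=\mathsf B(t)+\lambda t-t^2/2$. Let $t_j$ be the value of $\langle M^+\rangle/\tau$ at the completion of $\cC^j$, with $t_0=0$. We use Proposition~\ref{prop:rho} and Lemma~\ref{lem:vol} for large clusters, and (K2), (K3) and Lemma~\ref{lem:cap}(b) for small ones. They give
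\begin{equation}\label{eq:times}
\sum_j\big|t_j-t_{j-1}-\rho S_{\cC^j}/\tau\big|+\sum_j\big|t_j-t_{j-1}-\mu(\cC^j)\big|=o_P(1).
\end{equation}

Let $S_j^+$ and $S_j^-$ be the sums of $S$ over the positive and the negative clusters found up to the completion of $\cC^j$. Write $I_j$ as the final $\nu$ times the increment of $T$, plus the initial $T$ times the increment of $\nu$. Up to errors whose absolute values add up to $o_P(\sqrt N)$,
\[
I_j=\frac\rho m(S_j^++S_j^-)S_{\cC^j}+(S_{j-1}^+-S_j^-)\frac\rho mS_{\cC^j}=\frac\rho m\big((S_j^+)^2-(S_{j-1}^+)^2\big).
\]
The negative clusters have cancelled. By \eqref{eq:times} and \eqref{eq:constants}, $\sum_{i\le j}I_i=\sqrt\tau\,(t_j^2/2+o_P(1))$. So \eqref{eq:balance} becomes
\begin{equation}\label{eq:ends}
W(t_j)=-\tau^{-1/2}\sum_{i\le j}z_i+o_P(1),\qquad\text{uniformly in }j.
\end{equation}

We have no estimate on $T$ in the middle of a cluster. We claim that nevertheless
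\begin{equation}\label{eq:middle}
\min_{[t_{j-1},t_j]}W\ge W(t_{j-1})-o_P(1),\qquad\text{uniformly in }j.
\end{equation}
While a positive cluster grows, both $\nu$ and $T$ increase. For times $t\le t'$ in $[t_{j-1},t_j]$, \eqref{eq:Z} therefore gives
\begin{equation}\label{eq:drop}
0\le\frac{Z_{t'}}{\sqrt\tau}\le\frac{Z_t}{\sqrt\tau}+\mathsf B(t')-\mathsf B(t)+\Big(\lambda-\frac{\sqrt\tau\,T_t}{m}\Big)(t'-t).
\end{equation}
Taking $t=t_{j-1}$ shows that $\sup Z=O_P(\sqrt N)$.

Let $\sigma$ be the first time at which, within some interval $[t_{j-1},t_j]$, the process $W$ reaches $W(t_{j-1})-\eps$. Suppose that $\sigma<\infty$, $Z_\sigma\le L\sqrt N$ and $|T_\sigma|\le LN$. With conditional probability at least $p(\eps,L)>0$, two things happen in the next unit of time: $W$ rises by less than $\eps/2$, and $\mathsf B$ falls so far that the right side of \eqref{eq:drop}, with $t=\sigma$, becomes negative. The cluster must then be completed within this time, with $W(t_j)\le W(t_{j-1})-\eps/2$. By \eqref{eq:ends} this has vanishing probability. Letting $n\to\infty$ and then $L\to\infty$ shows that $\P[\sigma<\infty]\to0$, which is \eqref{eq:middle}.

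Let $(W,\mathcal Z)$ be a subsequential limit of $W$ and the set $\{t_j\}$, the latter in the Hausdorff metric. By \eqref{eq:ends}, $W$ is non-increasing on $\mathcal Z$. By \eqref{eq:ends} and \eqref{eq:middle}, on each gap $(t,t')$ of $\mathcal Z$ we have $W\ge W(t)=W(t')$. Almost surely no local minimum of $W$ equals an earlier running minimum. So the gaps are exactly the excursions of $W$ above its running minimum that end by time $\max\mathcal Z$.

As $s\to\infty$, $\max\mathcal Z\to\infty$ in probability by \eqref{eq:zsum}, and $K(s)$ captures all large clusters by (K1). With \eqref{eq:times} this proves convergence of the ranked volumes in the product topology. Finally, \eqref{eq:tail} gives $\E\sum_{|\cC|\le\delta N}|\cC|^2\le C\sqrt\delta N^2$, which yields convergence in $\ell^2$.
\end{proof}

\section{Intrinsic balls and tightness}\label{sec:tight}
This section supplies the a priori geometric estimates. Let $\Ball(x,r)$ be the ball for the distance along open edges. For $x,y$ in the same cluster, let $\Piv(x,y)$ be the set of open edges whose removal separates $x$ from $y$, and put
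\[
\Theta(x,y)=\sum_{zz'\in\Piv(x,y)}\big(|\psi_z|^{-1}+|\psi_{z'}|^{-1}\big).
\]

\begin{proposition}\label{prop:tight}
The following hold under either law.
\begin{enumerate}
\item[(a)] For each $r>0$, the minimum of $|\Ball(x,r\sqrt N)|/N$ over the vertices $x$ of large clusters is bounded away from zero in probability.
\item[(b)] The largest diameter of a cluster of $\{\psi>\theta\kappa\}$ contained in a large cluster, divided by $\sqrt N$, tends to zero in probability as $n\to\infty$ and then $\theta\to\infty$.
\item[(c)] Let $x,y$ be independent uniform vertices of a large cluster, and let $\eps_n\to0$. Then $\Theta(x,y)1\{|\Piv(x,y)|\le\eps_n\sqrt N\}=o_P(\sqrt N)$.
\end{enumerate}
\end{proposition}

Part (a) is the lower mass bound of \cite{ALW}. It bounds covering numbers, and hence diameters. So large clusters, with the metric $\sd/\sqrt N$ and the measure $\mu$, are GHP-tight, and their limits have full support. Since $\sR\le\sd$, the same is true for $\sR/\sqrt N$.

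Call a cluster \emph{$(r,\delta)$-thin} if it has diameter at least $r$ and contains a vertex $x$ with $\w(\Ball(x,r))\le\delta r^2$.

\begin{lemma}\label{lem:thin}
Let $\delta<1$, and let $r\in[2,\sqrt N]$ be a power of two. The expected number of $(r,\delta)$-thin clusters under $\Q$ is at most $C\delta^4n/r^3$.
\end{lemma}

We first deduce the proposition from this lemma.

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
By Corollary~\ref{cor:transfer} we may work under $\Q$. By Lemma~\ref{lem:animal}, for $v\le N$, every connected set of at most $v$ vertices has $\w\le Cv$, outside an event of probability $ne^{-v}$. With Lemma~\ref{lem:thin}, this proves (a).

For (b), we compare levels by the Cameron--Martin formula, as in \cite{DPR}. Let $\eta=\theta\kappa$ and $Y=\cE_\kappa(1,\psi)=\kappa T_V$. The law of $\psi-\eta$ has density $\exp(-\eta Y-\eta^2\Var Y/2)$ with respect to $\Q$. By \eqref{eq:proj} and \eqref{eq:poincare}, the conditional expectation of this density given a positive cluster $\cC$ is
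\[
\exp\Big(-\eta\kappa S_\cC-\frac{\eta^2}2\min\{\cE_\kappa(f):f|_\cC=1\}\Big)\le e^{-c\theta^2\min(|\cC|/N,1)} .
\]
So the expected number of clusters of $\{\psi>\eta\}$ with diameter at least $r\sqrt N$ is at most
\[
\E_\Q\sum_\cC1\{\diam\cC\ge r\sqrt N\}\,e^{-c\theta^2\min(|\cC|/N,1)} .
\]
We may assume $r\le1$, and round $r\sqrt N$ down to a power of two. Thin clusters contribute at most $C\delta^4r^{-3}$. The others have at least $c\delta r^2N$ vertices, outside an event of superpolynomially small probability, so their expected number is bounded by (K1). Let $\theta\to\infty$ and then $\delta\to0$.

For (c), Lemma~\ref{lem:small} gives $\E[|\psi_z|^{-1}\mid\omega]\le C\E[\Lambda_z\mid\omega]$ if $z$ has an open edge. The set $\Piv(x,y)$ is determined by $\omega$ and lies on a geodesic. Suppose that $\sd(x,y)\le L\sqrt N$ and $|\Piv(x,y)|\le\eps_n\sqrt N$. By Lemma~\ref{lem:animal} and Cauchy--Schwarz, the sum of $\Lambda_z$ over the endpoints of these edges is at most $C\sqrt{\eps_nLN}$, again outside an event of superpolynomially small probability. By \eqref{eq:chi}, the expected sum of $\Theta(x,y)$ over all such pairs is $o(N^{5/2})$. Diameters of large clusters are $O_P(\sqrt N)$ by (a), so (c) follows.
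\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
We adapt the recursion of \cite{NP,KN}; compare \cite{GN}. Starting from a state, let generation $j$ be the set of vertices of $\cD$ at open distance $j$ from $\cA$. Find it by following the edges from generation $j-1$ up to their first zeros. If generation $j$ is non-empty, the result is a state in which it is the active set.

Let $\pi(r)$ be the supremum over all states of $\Pr[\text{generation $r$ is non-empty}]/\w(\cA)$. If $\w(\cD)<\eps r^2$, some generation in $[r,2r]$ has $\w\le\eps r$. Use the Markov property at the first such generation, together with Lemma~\ref{lem:tail}. For $\eps r^2\le N$ we obtain
\[
\pi(3r)\le\frac C{r\sqrt\eps}+\eps r\,\pi(r)^2 .
\]
Also $\pi(1)\le1$. Taking $L$ large and $\eps=L^{-4/3}$, induction gives $\pi(3^j)\le L3^{-j}$. Hence $\pi(r)\le C/r$ for $r\le\sqrt N$.

Let $F_y(r,\delta)$ be the event that some vertex is at open distance $r$ from $y$ and that $\w(\Ball(y,r))\le\delta r^2$. Split the generations from $y$ into eleven blocks of length $\lfloor r/11\rfloor$. On $F_y(r,\delta)$ the search survives the first block. Each even block contains a first generation with $\w\le C\delta r$, from which the search survives $\lfloor r/11\rfloor$ further steps. Therefore
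\begin{equation}\label{eq:F}
\Q[F_y(r,\delta)\mid\psi_y]\le C(1+|\psi_y|)\delta^5/r .
\end{equation}
This also holds for $r<11$, since the event is then empty unless $\delta\ge1/11$.

Let $x$ witness that its cluster is $(r,\delta)$-thin. Put $r_j=2^{-j}r$ and $v_j=8^{-j}\delta r^2$. Let $j\ge1$ be the first index with $\w(\Ball(x,r_j))>v_j$; this happens by the time $r_j=1$. For every $y\in\Ball(x,r_j)$ we have $\w(\Ball(y,r_j))\le v_{j-1}$, so $F_y(r_j,8\delta2^{-j})$ occurs. These vertices $y$ have total weight greater than $v_j$. By \eqref{eq:F}, the expected number of thin clusters is at most
\[
\sum_{j\ge1}\frac{Cn(\delta2^{-j})^5}{v_jr_j}\le\frac{C\delta^4n}{r^3}.\qedhere
\]
\end{proof}

\section{Identification of the limit}\label{sec:limit}
From now on, distances and resistances in discrete graphs are divided by $\sqrt N$ unless stated otherwise. The main results follow from two propositions.

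\begin{proposition}[Limit up to random factors]\label{prop:random}
Let $h=h(\lambda)$. Every joint subsequential limit of $(\scC_i^h,\sd,\mu)_i$ and $(\scC_i^h,\sR,\mu)_i$ can be realized as $(\cM_i^\lambda,\alpha\sd,\mu)_i$ and $(\cM_i^\lambda,\alpha'\sR,\mu)_i$. Here $\alpha,\alpha'\in(0,\infty)$ are random variables that do not depend on $i$.
\end{proposition}

\begin{proposition}[The factors are deterministic]\label{prop:det}
Take a subsequence along which the largest cluster under $\Q$ converges in law for both metrics. Then $\alpha$ and $\alpha'$ are constants, and they are the same for all $\lambda$ and all further subsequences.
\end{proposition}

\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
The numbers $\tau$ and $b$ are given by \eqref{eq:constants}. Using unscaled distances in $\scC_1^0$, define $a$ by
\[
\E\exp(-\diam(\scC_1^0)/a)=\E\exp(-\diam(\cM_1^0)),
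\]
and define $a'$ in the same way from the resistance diameters. By tightness, every sequence of graphs has a subsequence as in Proposition~\ref{prop:det}. Along it $a/\sqrt N\to\alpha$ and $a'/\sqrt N\to\alpha'$, and the convergence in the theorem holds. It therefore holds along the whole sequence. As the sequence of graphs was arbitrary, $a/\sqrt N$ and $a'/\sqrt N$ lie in a compact subset of $(0,\infty)$ that depends only on $D$ and $\gamma$, once $n$ is large.

Part (a) of the corollary is immediate. By \cite[Theorem 1.2]{Cr2}, pointed GHP convergence of compact resistance spaces with fully supported measures implies weak convergence of the associated Markov processes, in a suitable common embedding. Together with Skorokhod's representation theorem, this gives (b).
\end{proof}

\subsection{Blobs and links}
Fix $\lambda$ and $\theta>0$, and put $\eta=\theta\tau^{-1/2}$. We call the clusters at level $h(\lambda-\theta)=h(\lambda)+\eta$ \emph{blobs}, and list them by decreasing volume as $A_1,A_2,\dots$. Let $\omega_\lambda$ be the open graph at level $h(\lambda)$.

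Let $\mathcal H$ be generated by the vertex values and the edges open at the higher level, and write $\psi=\varphi-h(\lambda-\theta)$. Given $\mathcal H$, the remaining edges belong to $\omega_\lambda$ independently. By \eqref{eq:open}, an edge $xy$ between distinct blobs does so if and only if a Poisson variable of mean $2\eta(\psi_x+\psi_y+\eta)$ is positive. These means are uniformly $o_P(1)$. By Propositions~\ref{prop:contact} and~\ref{prop:rho}, Lemma~\ref{lem:vol} and \eqref{eq:constants}, their sum over the edges between $A_i$ and $A_j$ is
\begin{equation}\label{eq:rate}
\frac{2\eta\rho}mS_{A_i}S_{A_j}+o_P(1)=\theta\mu(A_i)\mu(A_j)+o_P(1).
\end{equation}

Let $I=I_n\to\infty$ slowly. A \emph{link} is an edge of $\omega_\lambda$ between distinct blobs of rank at most $I$. Let $\Gamma$ be the multigraph formed by the links on $\{1,\dots,I\}$, with masses $\mu(A_i)$. Let $H$ be $\omega_\lambda$ with the links removed. Given $\mathcal H$, the links are independent of $H$. By Theorem~\ref{thm:vol} and \eqref{eq:rate}, if $I$ grows slowly enough, we can couple $\Gamma$ with $\Gamma_\theta$ so that w.h.p.\ $\Gamma$ is the restriction of $\Gamma_\theta$ to $\{1,\dots,I\}$, and $\sum_{i\le I}|\mu(A_i)-s_i|=o_P(1)$.

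The next lemma shows that connections through small blobs do not matter.

\begin{lemma}[Links account for all connections]\label{lem:links}
Fix $J\geq1$.
\begin{enumerate}
\item[(a)] W.h.p., for each $i\le J$, the cluster $\scC_i^h$ contains the blobs of the $i$-th largest component of $\Gamma$. The rest of this cluster has mass $o_P(1)$.
\item[(b)] W.h.p.\ the following holds for every set $F$ of pairs in $\{1,\dots,J\}$. After deleting the links between the pairs in $F$, two blobs of rank at most $J$ are connected in $\omega_\lambda$ if and only if they are connected in $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a joint subsequential limit of $\Gamma$, the cluster masses $(c_l)$, and the ranks of the clusters that contain $A_1,A_2,\dots$. These ranks are tight by Theorem~\ref{thm:vol}. Each component of $\Gamma_\theta$ is thereby assigned to a cluster, and the components assigned to cluster $l$ have total mass at most $c_l$. So the sum of the squared component masses is at most $\sum_lc_l^2$.

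By \eqref{eq:MC} and Theorem~\ref{thm:vol}, these two finite sums have the same law. They are therefore almost surely equal, and the assignment is a mass-preserving bijection. This proves (a), and (b) for $F=\emptyset$.

For general $F$, condition on $\mathcal H$ and $H$. The configuration after deletion has the law of the original one conditioned on having no links between the pairs in $F$. By \eqref{eq:rate}, the conditioning event has probability $e^{-O_P(1)}$. So (b) follows from the case $F=\emptyset$.
\end{proof}

\begin{lemma}[Uniform endpoints]\label{lem:uniform}
If $I$ grows slowly enough, one can construct a family of \emph{new links} with the following properties. Given $\mathcal H$ and $H$, it is a Poisson process of intensity $\theta\,\mu\otimes\mu$ on $\bigcup_{i<j\le I}A_i\times A_j$. W.h.p.\ it induces the multigraph $\Gamma$. The graph $\tilde\omega$ obtained by adding the new links to $H$ then has the same clusters as $\omega_\lambda$, and $\sd$ and $\sqrt\sR$ change uniformly by $o_P(1)$.
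\end{lemma}
\begin{proof}
Fix $i<j$ and $\eps>0$. Call the clusters at level $h(\lambda-\theta')$ \emph{sub-blobs}. By Proposition~\ref{prop:tight}(b), we can choose $\theta'>\theta$ so that, with probability close to one, all sub-blobs in $A_i$ and $A_j$ have diameter at most $\eps$. By Lemma~\ref{lem:links}(a) for these two levels, boundedly many sub-blobs carry all but $\eps$ of the mass of $A_i$ and $A_j$.

For large sub-blobs $A'\subset A_i$ and $A''\subset A_j$, the intensity of links between $A'$ and $A''$ is $\theta\mu(A')\mu(A'')+o_P(1)$. This is the computation \eqref{eq:rate}, with Proposition~\ref{prop:contact} applied at the level of the sub-blobs. The change of level alters each of the $O_P(\sqrt N)$ means by only $O(\kappa^2)$.

The total intensities on $A_i\times A_j$ also agree, by \eqref{eq:rate}. Hence the Prokhorov distance between the link intensity and $\theta\mu\otimes\mu$ on $A_i\times A_j$, for the intrinsic metrics of the blobs, is $o_P(1)$. Both measures are $\mathcal H$-measurable. So we can couple the two Poisson processes, independently of $H$, so that w.h.p.\ their points correspond and the endpoints are displaced by $o_P(1)$ within their blobs.

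If $I$ grows slowly, the square roots of all displacements add up to $o_P(1)$. Moving one endpoint along a path of length $\ell$ changes distances by at most $\ell$. Rerouting the unit current along this path shows that it changes $\sqrt\sR$ by at most $\sqrt\ell$.
\end{proof}

\subsection{Exchangeability along the skeleton}
\begin{proof}[Proof of Proposition~\ref{prop:random}]
Fix $k\ge2$. We work with $\tilde\omega$, and now write $\Gamma$ for the multigraph of the new links. Sample $k$ uniform vertices from the blobs of each of the $k$ largest components of $\Gamma$. By Lemma~\ref{lem:links}(a), this is asymptotically the same as sampling from the $k$ largest clusters.

\emph{Step 1: reduction to a finite network.} By Lemma~\ref{lem:skeleton}, the blobs in the skeleton of $\Gamma$ have tight ranks for fixed $\theta$. Delete the skeleton links from $\tilde\omega$. By Lemma~\ref{lem:links}(b), w.h.p.\ the skeleton blobs then lie in distinct components, which we call \emph{pieces}.

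For an ordinary blob $A$, let $\xi_A$ be the distance in its piece between the endpoints of its two skeleton links. Let $\xi'_A\le\xi_A$ be the corresponding resistance. To compute distances or resistances between marks, we may replace this piece by a single edge of length $\xi_A$ or resistance $\xi'_A$.

In Steps 1 and 2, $o_P$ and $O_P$ refer to $n\to\infty$ followed by $\theta\to\infty$. By Proposition~\ref{prop:tight}(b), all skeleton blobs have diameter $o_P(1)$. In particular $\max_A\xi_A=o_P(1)$. The non-ordinary pieces contain $O_P(1)$ marks and endpoints of skeleton links in total, all lying in their skeleton blobs. Contracting these pieces therefore changes $\sd$ and $\sqrt\sR$ between marks by $o_P(1)$. The links themselves have negligible total length. It remains to find the sums of the $\xi_A$ and of the $\xi_A'$ along each segment.

\emph{Step 2: permuting the ordinary blobs.} Condition on $\mathcal H$ and $H$. List the new links in a uniformly random order, with random orientations. The result is a list of vertices, two for each link, whose probability depends only on its length. Let $\hat P$ be the product of this law with the measure $\mu^{\otimes k^2}$ on $(\bigcup_{i\le I}A_i)^{k^2}$, which describes the marks.

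Let $\mathcal O_L$ be the set of configurations with three properties: the $k$ groups of marks lie in $k$ distinct components of $\Gamma$, one for each group; these components have total mass at most $L$; and the squared masses of the other components add up to at most $L$. Since $k\ge2$,
\[
\hat P(\mathcal O_L)\le(L^2+L)^{k^2/2}.
\]

Suppose that there are $p$ ordinary blobs. Each fills two positions in the list with the endpoints of its skeleton links. Let the symmetric group act by permuting the contents of these $p$ ordered pairs of positions. This relabels the ordinary vertices of the skeleton and leaves all other links in place. So it preserves $\hat P$, the set $\mathcal O_L$, the pieces and the value $\xi_A$ of each blob. It also preserves the number $p_\sigma$ of ordinary blobs on each segment $\sigma$.

Let $\bar\xi$ be the average of the $\xi_A$. Under a uniform permutation, the values on $\sigma$ form a sample without replacement. Hence the average over each orbit of
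\[
\Xi=\sum_\sigma\Big(\sum_{A\in\sigma}\xi_A-p_\sigma\bar\xi\Big)^2
\]
is at most $\sum_A\xi_A^2$. It follows that $\hat P(\mathcal O_L,\ \Xi>t\sum_A\xi_A^2)\le\hat P(\mathcal O_L)/t$.

Where the marked components have mass at least $1/L$, the true law of links and marks has density at most $L^{k^2}$ with respect to $\hat P$. By \eqref{eq:MC}, for large $L$ this condition and $\mathcal O_L$ hold with probability close to one, uniformly in $\theta$. We conclude that
\[
\Xi=O_P(1)\sum_A\xi_A^2=o_P(p\bar\xi).
\]
Put $\alpha=\theta\bar\xi$. Since $p=O_P(\theta)$, every segment satisfies
\[
\sum_{A\in\sigma}\xi_A=\alpha\,\frac{p_\sigma}\theta+o_P(\sqrt\alpha).
\]
The same argument applies to the $\xi'_A$, with a factor $\alpha'\le\alpha$.

By Lemma~\ref{lem:skeleton}, the numbers $p_\sigma/\theta$ converge to the segment lengths of $\cM^\lambda$. The distance between two marks in the same cluster is tight by Proposition~\ref{prop:tight}(a), so $\alpha$ is tight. Thus every subsequential limit of the masses, distances and resistances of the marked clusters is that of $\cM^\lambda$, with the two metrics multiplied by random factors $\alpha\ge\alpha'\ge0$. These factors remain tight as $k\to\infty$, so the same holds for infinite samples. A compact metric measure space with full support is almost surely determined by its mass and the distances in an infinite sample. This identifies the GHP limit.

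\emph{Step 3: the factors are positive.} Let $x,y$ be independent uniform vertices of $\scC_1^h$, and now let $\psi=\varphi-h(\lambda)$. Fix $\theta$ large. With probability close to one, the blob of $x$ is a leaf of the skeleton and does not contain $y$. By Lemma~\ref{lem:links}(b), its skeleton link then belongs to $\Piv(x,y)$. This edge is closed at level $h(\lambda)+\eta$.

On the other hand, condition on $\omega_\lambda$, the vertex values, $x$ and $y$. By \eqref{eq:open} and the concavity of $1-e^{-t}$, an open edge $zz'$ is closed at the higher level with probability at most $\eta(1/\psi_z+1/\psi_{z'})$. So some edge of $\Piv(x,y)$ closes with conditional probability at most $\eta\,\Theta(x,y)$.

It follows that $\Theta(x,y)/\sqrt N$ is bounded away from zero in probability. By Proposition~\ref{prop:tight}(c), so is $|\Piv(x,y)|/\sqrt N$. The latter is a lower bound for the rescaled resistance between $x$ and $y$. Hence $\alpha'>0$ almost surely.
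\end{proof}

\subsection{The scale factors are deterministic}
\begin{proof}[Proof of Proposition~\ref{prop:det}]
The argument is the same for both metrics. By Proposition~\ref{prop:random} and Lemma~\ref{lem:density}, in every subsequential limit under $\P$, any two large positive clusters have a common density.

This property transfers to $\Q$. Otherwise, a limiting pair under $\Q$ would lie with positive probability in a compact set of pairs without a common density. Corollary~\ref{cor:transfer}, applied to slowly shrinking neighborhoods of this set, gives a contradiction. By sign symmetry, the property then holds under $\Q$ for large clusters of either sign.

Take the monotone coupling with $s=1$. Let $A$ be the largest cluster in $K(1)$, and let $B$ be the largest cluster of $\psi$ outside $K(1)$. Let $B'$ be the cluster of $\psi'$ that contains $B$, and let $A'$ be the largest cluster of $\psi'$. All four are large by Lemma~\ref{lem:abundant}. Pass to a joint subsequential limit, keeping the same letters.

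The inclusion of $B$ in $B'$ does not increase distances or, by Rayleigh's monotonicity principle, resistances. By the Arzel\`a--Ascoli theorem, it gives in the limit a $1$-Lipschitz map $\iota:B\to B'$ with $\iota_*\mu_B\le\mu_{B'}$. Such a map does not increase Hausdorff measure, so
\[
\chi(B)\mathscr H(B)=\mu_B(B)\le\mu_{B'}(\iota(B))=\chi(B')\mathscr H(\iota(B))\le\chi(B')\mathscr H(B).
\]
Since $0<\mathscr H(B)<\infty$, we obtain $\chi(A)=\chi(B)\le\chi(B')=\chi(A')$ almost surely.

The variables $\chi(A)$ and $\chi(A')$ are independent. They have the same law, because $\chi(A)$ equals the density of the largest cluster of $\psi$. They are therefore equal to a constant $\chi$, determined by the limit law of the largest cluster under $\Q$. Transferring back as above, large clusters under $\P$ have limiting density $\chi$ for every $\lambda$. By Lemma~\ref{lem:density}, the scale factor is $(\chi_0/\chi)^{1/2}$.
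\end{proof}

\end{document}
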